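\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\jr}{\langle r\rangle}
\newcommand{\dif}{\,\mathrm d}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}

\title[The logarithmic Choquard equation]{The logarithmic Choquard equation: rigidly rotating multi-solitons}
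\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\subjclass[2020]{35Q55, 35C08, 37K55}
\keywords{Logarithmic Choquard equation; planar Schr\"odinger--Newton system; multi-soliton; relative equilibrium; small divisors}

\begin{abstract}
We construct, for every $N\ge2$, finite energy solutions of
\[
 i\partial_t\psi+\Delta\psi=\frac1{2\pi}\bigl[\ln\abs{x}*\abs{\psi}^2\bigr]\psi\qquad\text{in }\R\times\R^2
\]
that consist of $N$ groundstates \emph{orbiting each other for all time} at the vertices of a regular polygon. The admissible angular velocities form a set of density one at the origin. For the three-dimensional equation, multi-solitons are known for all positive times only along escaping orbits, beginning with the work of J.~Krieger, Y.~Martel and P.~Rapha\"el (Comm. Pure Appl. Math., 2009).
\end{abstract}
\maketitle

\section{Introduction}

We study the planar Schr\"odinger--Newton equation
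\begin{equation}\label{eqSN}
 i\partial_t\psi+\Delta\psi=\bigl[\Phi*\abs{\psi}^2\bigr]\psi\quad\text{in }\R\times\R^2,
 \qquad \Phi(x)=\frac{1}{2\pi}\ln\abs{x},
\end{equation}
which describes a quantum wave attracted by its own gravitational field. Its standing waves $e^{iat}Q$ solve the logarithmic Choquard equation
\begin{equation}\label{eqChoquard}
 -\Delta Q+aQ+\bigl[\Phi*Q^2\bigr]Q=0\qquad\text{in }\R^2.
\end{equation}

The theory of a single groundstate is well developed. In three dimensions its uniqueness is due to E.\,H.~Lieb \cite{Lieb} and its nondegeneracy to E.~Lenzmann \cite{Lenzmann}; see \cite{FLZ,XZZ} for recent work on general Riesz kernels. In the plane, Ph.~Choquard, J.~Stubbe and M.~Vuffray \cite{CSV} treated the radial problem, and J.~Stubbe \cite{Stubbe} introduced the energy space $X$ with norm
\[
 \norm{u}_X^2=\int_{\R^2}\abs{\nabla u}^2+\bigl(1+\ln(1+\abs{x})\bigr)\abs{u}^2.
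\]
We start from the following results of S.~Cingolani and T.~Weth and of D.~Bonheure, S.~Cingolani and J.~Van Schaftingen.

\begin{theorem}[\cite{CW,BCVS}]\label{thmKnown}
For every $a>0$, equation \eqref{eqChoquard} has a unique positive radial solution $Q\in X$. It minimizes the action on the Nehari manifold, it decays faster than every exponential, and the kernel of the linearization of \eqref{eqChoquard} at $Q$, on real functions, is spanned by $\partial_1Q$ and $\partial_2Q$.
\end{theorem}

A principal motivation for nondegeneracy, stressed in \cite{BCVS}, is the \emph{effective motion of solitary waves}: distant groundstates should move as point masses. On finite time intervals, results of this type for Hartree equations go back to J.~Fr\"ohlich, T.-P.~Tsai and H.-T.~Yau \cite{FTY}. In three dimensions, J.~Krieger, Y.~Martel and P.~Rapha\"el \cite{KMR} have constructed two-soliton solutions that follow hyperbolic or parabolic Kepler orbits as $t\to+\infty$, and Y.~Wu \cite{Wu1} has extended this to any number of solitons (see also \cite{GSW} in four dimensions). These constructions use that the solitons escape from each other. Along elliptic orbits, only a finite time result is available \cite{Wu2}.

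In the plane, the two-body problem has no escaping orbit. Groundstates with $\int Q^2=2\pi M$ are expected to obey
\begin{equation}\label{eqNbody}
 \ddot x_j=-2M\sum_{l\ne j}\frac{x_j-x_l}{\abs{x_j-x_l}^2},
\end{equation}
whose simplest solutions are the regular $N$-gons of radius $\sqrt{(N-1)M}/\Omega$ turning with angular velocity $\Omega$. Identifying $\R^2$ with $\C$, one is led to look for solutions $\psi(t,x)=e^{i\omega t}U(e^{-i\Omega t}x)$ of \eqref{eqSN}, that is, to solve
\begin{equation}\label{eqRot}
 -\Delta U+i\Omega\,\partial_\theta U+\bigl(\omega+\Phi*\abs{U}^2\bigr)U=0\qquad\text{in }\R^2,
\end{equation}
where $\theta$ is the polar angle. R.~Harrison, I.~Moroz and K.\,P.~Tod \cite[\S5]{HMT} have computed two-lump solutions of this form numerically in a bounded box. For stellar dynamics, where the matter can be taken compactly supported, relative equilibria have been constructed by J.~Campos, M.~del Pino and J.~Dolbeault \cite{CDD}.

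Our main result is that the rotating polygons, and in particular the circular binary, are followed \emph{for all time} by exact solutions of \eqref{eqSN}.

\begin{theorem}\label{thmMain}
Let $N\ge2$ and $\kappa$ be integers, let $Q$ be given by Theorem~\ref{thmKnown} and let $M=\frac1{2\pi}\int Q^2$. There exist $C>0$ and a Borel set $\mathcal C\subset(0,+\infty)$ with
\[
 \lim_{t\to0^+}\frac{\abs{\mathcal C\cap(0,t)}}{t}=1
\]
such that for every $\Omega\in\mathcal C$ there are $\omega\in\R$ and a smooth solution $U$ of \eqref{eqRot} with $(1+\abs{x})U\in H^1(\R^2)$ and $\int\abs{U}^2=N\int Q^2$. The corresponding solution $\psi$ of \eqref{eqSN} satisfies
\[
 \sup_{t\in\R}\,\Bigl\lVert\psi(t)-e^{i\omega t}\sum_{j=0}^{N-1}e^{2\pi i\kappa j/N}e^{i\dot x_j(t)\cdot x/2}\,Q\bigl(x-x_j(t)\bigr)\Bigr\rVert_{H^1(\R^2)}\le C\Omega,
\]
where $x_j(t)=\varrho_\Omega e^{i\Omega t+2\pi ij/N}$ and $\Omega\varrho_\Omega\to\sqrt{(N-1)M}$ as $\Omega\to0$.
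\end{theorem}

To our knowledge, these are the first exact multi-solitons of a Schr\"odinger--Newton equation that follow a bounded $N$-body orbit. We do not know whether the exceptional velocities can be removed, and we make no claim about stability.

The difficulty is that the logarithmic potential does not compensate the centrifugal force. Far from the solitons, the angular mode $e^{im\theta}$ feels the potential $m^2/r^2-\Omega m+\omega+NM\ln r$. For large $m$, this is negative in an annulus that extends from $r\approx\sqrt{m/\Omega}$ to a radius exponentially large in $m$. The energy levels of these annuli accumulate at every real number, so that \eqref{eqRot} is a \emph{small divisor problem}. The solitons leak mass into the annuli, and the total is finite only if the amplitudes decay exponentially in $m$. For the binary, the quadrupole field couples neighbouring annuli with a strength of order $1/(\Omega^2m)$. This is not summable, so one must expect infinitely many resonances for a typical $\Omega$.

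We use a Newton scheme with exclusion of parameters by variation of eigenvalues, as in W.~Craig and C.\,E.~Wayne \cite{CrW}, J.~Bourgain \cite{Bourgain} and M.~Berti and Ph.~Bolle \cite{BB}; see \cite{HHM} for a related desingularization of periodic vortex motion. In such schemes the decay of the inverse usually comes from a separation property of the resonances. We have no such property, and we show that it suffices to \emph{count the resonances on average}. Conjugation by a complex exponential weight, as in J.-M.~Combes and L.~Thomas \cite{CT}, preserves invertibility. A certain determinant therefore has no zeros, and Harnack's inequality bounds it from below (Lemma~\ref{lemHarnack}). This step is akin to the subharmonicity arguments of \cite{Bourgain}. The count (Proposition~\ref{propCount}) is in the spirit of Wegner's estimate \cite{Wegner} and of the weak $L^1$ resolvent bounds of \cite{AENSS}.

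The article has the following structure. Section~\ref{secFrame} fixes the framework. In Section~\ref{secApprox} we derive from Theorem~\ref{thmKnown}, by a reduction of Floer--Weinstein type \cite{FW}, an approximate solution with a superexponentially small error. Section~\ref{secWeights} contains the weighted estimates, Section~\ref{secRes} the exclusion of resonances, and Section~\ref{secNewton} the iteration and the proof of Theorem~\ref{thmMain}.

\section{Functional framework}\label{secFrame}

Functions are complex-valued, and their spaces are regarded as real spaces with $\ip fg=\operatorname{Re}\int f\bar g$. We write $\norm{\cdot}$ for the $L^2$ norm, $r=\abs{x}$, $\jr=1+r$ and
\[
 V[f,g]=\Phi*\operatorname{Re}(f\bar g).
\]
The form $\ip{V[f_1,f_2]f_3}{f_4}$ is bounded on $X$ \cite[\S2]{BCVS}. If $f,g$ are supported in $B_R$ with $R\ge2$, then by the Sobolev inequality
\begin{equation}\label{eqVsup}
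 \abs{V[f,g](x)}\le C\ln(R+r)\norm f_{H^1}\norm g_{H^1}.
\end{equation}

\subsection{Coercivity at the groundstate}
Our parameter is the mass $\tau\in I=[M,2M]$. By scaling, the function $Q_\tau=\frac\tau MQ(\sqrt{\tau/M}\,\cdot)$ satisfies $\norm{Q_\tau}^2=2\pi\tau$ and solves \eqref{eqChoquard} with the frequency $a_\tau=\frac\tau M(a+\frac M2\ln\frac\tau M)>0$. We set
\[
 F_\alpha(u)=-\Delta u+(\alpha+V[u,u])u,\qquad \cL_\tau=F_{a_\tau}'(Q_\tau),\qquad Z_\tau=\partial_1Q_\tau,
\]
and $X_s=\{u\in X: u(\bar y)=\overline{u(y)}\}$.

\begin{lemma}\label{lemCoercive}
There exists $c>0$ such that $\ip{\cL_\tau f}f\ge c\norm f_X^2$ for every $\tau\in I$ and every $f\in X_s$ orthogonal to $Q_\tau$ and $Z_\tau$.
\end{lemma}

\begin{proof}
The form splits along $f=f_1+if_2$. On $f_2$, which is odd in $y_2$, it is the form of $-\Delta+a_\tau+V[Q_\tau,Q_\tau]$. This operator is nonnegative, with kernel spanned by $Q_\tau$.

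On real functions, $\cL_\tau$ has at most one negative eigenvalue, because $Q_\tau$ minimizes the action on a hypersurface. We have $\cL_\tau\partial_\tau Q_\tau=-(\partial_\tau a_\tau)Q_\tau$, with $\partial_\tau a_\tau>0$ and $\ip{Q_\tau}{\partial_\tau Q_\tau}=\pi$. Thus $\partial_\tau Q_\tau$ is a negative direction, whose orthogonal complement for the form is $Q_\tau^\perp$. The form is therefore nonnegative on $Q_\tau^\perp$ and vanishes there only on $\ker\cL_\tau$. Since $f_1$ is even in $y_2$ and orthogonal to $Z_\tau$, Theorem~\ref{thmKnown} gives $\ip{\cL_\tau f}f>0$ for $f\neq0$. The uniform bound follows from the compactness of $I$ and of the embedding $X\subset L^2$.
\end{proof}

\subsection{Angular splitting}
Let $\zeta=e^{2\pi i/N}$. We call $f$ \emph{symmetric} if $f(\zeta x)=\zeta^\kappa f(x)$ and $f(\bar x)=\overline{f(x)}$. Equivalently,
\[
 f=\sum_{m\in\kappa+N\Z}f_m(r)e^{im\theta}\qquad\text{with }f_m\text{ real}.
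\]
Norms of $f_m$ are those of $f_me^{im\theta}$. A family $\chi=(\chi_m(r))_m$ acts on symmetric functions by $(\chi f)_m=\chi_mf_m$.

For symmetric $f,g$ we write $V[f,g]=\sum_{j\in N\Z}V_j[f,g](r)e^{ij\theta}$, and we denote by $W[f,g]=V[f,g]-V_0[f,g]$ the nonradial part. With $r_<=\min(r,r')$ and $r_>=\max(r,r')$, the multipole expansion
\[
 \ln\abs{re^{i\theta}-r'e^{i\theta'}}=\ln r_>-\sum_{j\ne0}\frac1{2\abs j}\Bigl(\frac{r_<}{r_>}\Bigr)^{\abs j}e^{ij(\theta-\theta')}
\]
gives for $j\neq0$
\begin{equation}\label{eqMultipole}
 \abs{V_j[f,g](r)}\le\sum_{\abs{m-m'}=\abs j}\int_0^\infty\Bigl(\frac{r_<}{r_>}\Bigr)^{\abs j}\abs{f_m(r')g_{m'}(r')}\,r'\dif r'.
\end{equation}
Since $N\ge2$, only indices $\abs j\ge2$ occur in $W$.

\section{Approximate rotating solutions}\label{secApprox}

From now on $\Omega=1/L$ with $L$ large, and $F(U)$ denotes the left-hand side of \eqref{eqRot}.

\subsection{Reduction to a single soliton}
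Let $\rho$ range in a compact interval $I'\subset(0,+\infty)$ whose interior contains $\sqrt{(N-1)\tau}$ for all $\tau\in I$. For $u\in X_s$ we define the symmetric function
\[
 \cT u(x)=\sum_{j=0}^{N-1}\zeta^{\kappa j}(Tu)(\zeta^{-j}x),\qquad Tu(x)=e^{i\rho x_2/2}u(x-\rho L).
\]
We have
\begin{equation}\label{eqMagnetic}
 -\Delta+\frac iL\partial_\theta=\Bigl(-i\nabla-\frac{x^\perp}{2L}\Bigr)^2-\frac{\abs x^2}{4L^2},
\end{equation}
and the magnetic translation $T$ commutes with the first term on the right.

Let $d>0$ be a small constant. Let $\Theta$ be a radial cutoff at scale $dL$, equal to $1$ on $B_{3dL}$ and supported in $B_{4dL}$. We set
\begin{gather*}
 \cK(y,y')=\sum_{j=1}^{N-1}\Phi\Bigl(1+\frac{y-\zeta^jy'}{(1-\zeta^j)\rho L}\Bigr),\qquad b=\frac{\ln\bigl(N(\rho L)^{N-1}\bigr)}{2\pi},\\
 \cP(u)=\Theta\Bigl(\frac iL\partial_\theta u-\frac{\rho y_1}{2L}u+u\int\cK(\cdot,y')\Theta(y')\abs{u(y')}^2\dif y'\Bigr).
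\end{gather*}
If $u$ is supported in $B_{3dL}$, the terms of $\cT u$ have disjoint supports. By \eqref{eqMagnetic} and $\prod_{j=1}^{N-1}\abs{1-\zeta^j}=N$, we then have
\begin{equation}\label{eqCellIdentity}
 F(\cT u)=\cT\bigl(F_{\hat\alpha}(u)+\cP(u)\bigr),\qquad\hat\alpha=\omega-\frac{\rho^2}4+b\norm u^2.
\end{equation}
Since $\sum_{j=1}^{N-1}(1-\zeta^j)^{-1}=\frac{N-1}2$, we also have, on the support of the cutoffs,
\begin{equation}\label{eqK}
 \cK(y,y')=\frac{(N-1)(y_1+y_1')}{4\pi\rho L}+O\Bigl(\frac{\abs y^2+\abs{y'}^2}{L^2}\Bigr).
\end{equation}

\begin{lemma}\label{lemCell}
If $d$ is small and $L$ is large, there are $u\in X_s$, $\alpha\in\R$ and $\rho\in I'$, depending smoothly on $\tau\in I$, such that
\[
 F_\alpha(u)+\cP(u)=0,\qquad\norm u^2=2\pi\tau.
\]
In every $C^j$ norm with respect to $\tau$, we have $(u-Q_\tau,\alpha-a_\tau)=O(1/L)$ in $X\times\R$ and $\rho\to\sqrt{(N-1)\tau}$ as $L\to\infty$. For every $t>0$, the norm $\norm{e^{t\abs y}u}_{H^1}$ is bounded uniformly in $L$ and $\tau$.
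\end{lemma}

\begin{proof}
We first keep $\rho$ free and solve
\[
 F_\alpha(u)+\cP(u)=\mu Z_\tau,\qquad\norm u^2=2\pi\tau,\qquad\ip u{Z_\tau}=0
\]
for $(u,\alpha,\mu)$ near $(Q_\tau,a_\tau,0)$. Without $\cP$, the derivative of this system at that point is invertible by Lemma~\ref{lemCoercive}. The derivatives of $\cP:X_s\to X_s^*$ with respect to $(u,\rho)$ are bounded on bounded sets, uniformly in $L$. Moreover $\norm{\cP'(Q_\tau)}\le Cd$, and $\cP(Q_\tau)=O(1/L)$ together with its derivatives in $(\tau,\rho)$. For small $d$, the contraction principle and implicit differentiation give a solution with $(u-Q_\tau,\alpha-a_\tau,\mu)=O(1/L)$ in $C^j(I\times I')$ for every $j$.

We test the equation against $Z_\tau$. We have $\cL_\tau Z_\tau=0$ and $\ip{Q_\tau}{Z_\tau}=0$. By the decay of $Q_\tau$ and $Z_\tau$, we also have $\ip{\cP'(Q_\tau)(u-Q_\tau)}{Z_\tau}=O(L^{-2})$. With \eqref{eqK} and $\int y_1Q_\tau Z_\tau=-\pi\tau$, we obtain
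\[
 L\mu\norm{Z_\tau}^2=L\ip{\cP(Q_\tau)}{Z_\tau}+O(1/L)=\frac{\pi\tau}2\Bigl(\rho-\frac{(N-1)\tau}\rho\Bigr)+O(1/L).
\]
As $L\mu$ is bounded in every $C^j$, the remainder tends to $0$ in every $C^j$. The implicit function theorem provides $\rho(\tau)$ for which $\mu=0$.

Finally $V[u,u]\ge c\ln(1+\abs y)-C$. The operator $\frac iL\Theta\partial_\theta$ commutes with radial weights, and its form is at most $Cd\norm{\nabla f}\norm f$. The other terms of $\cP$ are bounded potentials. Testing the equation against $e^{2t\min(\abs y,t')}u$ and letting $t'\to\infty$ gives the decay.
\end{proof}

\subsection{Properties of the approximate solution}
We define, as functions of $\tau\in I$,
\[
 u^0=\Theta(4\,\cdot)\,u,\quad U^0=\cT u^0,\quad\omega=\alpha+\frac{\rho^2}4-2\pi\tau b,\quad\cV=\omega+V[U^0,U^0].
\]
This value of $\omega$ is kept in the whole construction. We set $r_1=4(2+\max I')L$, so that the support of $U^0$ lies in $B_{r_1/4-L}$.

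\begin{proposition}\label{propApprox}
For large $L$ the following properties hold uniformly in $\tau\in I$.
\begin{enumerate}
\item[(i)] We have $\norm{U^0}_{H^1}\le C$ and $\norm{U^0}_{C^4(I;H^1)}\le L^C$. Moreover $\norm{U^0}^2=2\pi N\tau+O(1/L)$ in $C^4(I)$, and $e^{tL}\norm{F(U^0)}\to0$ as $L\to\infty$ for every $t>0$.
\item[(ii)] For $r\ge r_1/4$ and $0\le l\le3$,
\[
 \Bigl\lvert\partial_\tau^l\Bigl(\cV-\tau\ln L-N\tau\ln\frac rL\Bigr)\Bigr\rvert\le C\Bigl(1+\frac{\ln r}L\Bigr).
\]
For $r\ge r_1$ and $j\ne0$, the Fourier coefficients of $\cV$ satisfy $\abs{\cV_j(r)}\le C4^{-\abs j}r_1^2/r^2$.
\item[(iii)] The operator $\cL^0=F'(U^0)$, acting on the symmetric functions of $H^1_0(B_{3r_1})$, has no eigenvalue in $(-cL^{-2},c)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By elliptic regularity for the equation of $u$ and its $\tau$-derivatives, $u^0$ is bounded in $C^4(I;H^5)$ by a power of $L$. Differentiating $\cT$ costs one derivative and a factor $CL$. The rest of (i) follows from Lemma~\ref{lemCell} and \eqref{eqCellIdentity}.

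For (ii), we write
\[
 \cV(x)=\omega+\norm{U^0}^2\,\Phi(x)+\sum_{j=0}^{N-1}\int\Phi\Bigl(1-\frac{\zeta^j(\rho L+y)}x\Bigr)\abs{u^0(y)}^2\dif y.
\]
The last sum and $\omega+(N-1)\tau\ln L$ are bounded in $C^3(I)$. The bound on $\cV_j$ follows from \eqref{eqMultipole}.

For (iii), let $U^t$ be obtained from $U^0$ by replacing $\rho L$ by $\rho L+t$ in $\cT$, and let $\mathcal I$ be the functional with derivative $F$. By \eqref{eqMagnetic}, only the centrifugal term and the interaction between distinct solitons depend on $t$. Hence
\[
 \frac{d^2}{dt^2}\mathcal I(U^t)\Big|_{t=0}=-\frac{N\norm{u^0}^2}{4L^2}-\bigl(1+o(1)\bigr)\frac{N(N-1)\norm{u^0}^4}{8\pi\rho^2L^2}.
\]
The left-hand side equals $\ip{\cL^0\partial_tU^t}{\partial_tU^t}+\ip{F(U^0)}{\partial_t^2U^t}$ at $t=0$, and $\norm{\partial_tU^t}\le C$. In view of (i), the first eigenvalue is at most $-cL^{-2}$.

To bound the second eigenvalue, take a partition of unity $\Theta_1^2+\Theta_2^2=1$ that respects the symmetries and has gradients $O(1/L)$. We choose $\Theta_1=1$ within distance $2dL$ of the points $\zeta^j\rho L$, and $\Theta_1=0$ beyond distance $3dL$. The nonlocal part of $\cL^0$ only involves the region where $\Theta_1=1$. Therefore
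\[
 \ip{\cL^0f}f\ge\ip{\cL^0\Theta_1f}{\Theta_1f}+\ip{\cL^0\Theta_2f}{\Theta_2f}-CL^{-2}\norm f^2.
\]
On the support of $\Theta_2f$ we have $\cV-\abs x^2/4L^2\ge\tau\ln L-C$, so the second term is at least $\norm{\Theta_2f}^2$. Writing $\Theta_1f=\cT g$ and differentiating \eqref{eqCellIdentity}, we see that the first term is
\[
 N\Bigl(\ip{\cL_\tau g}g+2b\ip{u^0}g^2+O(d+L^{-1})\norm g_X^2\Bigr).
\]
Since $b\to+\infty$ and $u^0\to Q_\tau$, Lemma~\ref{lemCoercive} shows that this is at least $c\norm g^2$ when $\ip g{Z_\tau}=0$, provided $d$ is small. So $\cL^0\ge c$ on a subspace of codimension one.
\end{proof}

\section{Weighted estimates for the linearized operator}\label{secWeights}

We use four large constants $J\ge1000$, $K$, $A$, $\Lambda$, chosen in this order, and then take $L$ large. The constants $C,c$ may depend on $Q,N,J,K$. They do not depend on $A$, $\Lambda$, $L$, $\tau$ or the parameter $\nu$ below.

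\subsection{Weights and norms}
Let $\eta$ be a smooth nondecreasing function with $\eta=0$ on $(-\infty,0]$ and $\eta=1$ on $[1,+\infty)$. We set $\sigma=K/L$ and
\begin{gather*}
 s(r)=\sigma\,\eta\Bigl(\frac r{r_1}-1\Bigr),\quad\ell(r)=J\ln\jr,\quad h(r)=\ln(L+r),\quad w(r)=\frac{L^2}{(L+r)^2},\\
 p_m(r)=\ell(r)+\abs{s(r)m-\ell(r)},\qquad\chi_m(r)=1-\eta\bigl(\sigma m-\ell(r)\bigr)\,\eta\Bigl(\frac r{r_1}-3\Bigr).
\end{gather*}
The weight $e^p$ measures decay both in $m$ and in $r$. The cutoff $\chi$ removes the classically allowed annuli. We have
\begin{equation}\label{eqp}
 p_m\ge\max(\ell,s\abs m),\quad\abs{p_m-p_{m'}}\le s\abs{m-m'},\quad p_m+p_{m'}\ge2\ell+s\abs{m-m'}.
\end{equation}
For $r\le r_1$ we have $p_m=2\ell\le C\ln L$. Where $\chi_m\ne1$ we have $p_m=\sigma m$. Moreover,
\begin{gather}
 \abs{p_m'}\le C\Bigl(1+\frac{\abs m}r\Bigr),\qquad\abs{p_m'}\le\frac CL\Bigl(1+\frac{\abs m}r\Bigr)\quad\text{if }r\ge r_1,\label{eqpprime}\\
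 \abs{\chi_m'}^2\le CL^{-2}w,\qquad\abs{\chi_m-\chi_{m'}}\le C\sigma\abs{m-m'}.\label{eqchi}
\end{gather}

Let $\beta_m=A\sigma$ if $m\ge L^2$ and $\beta_m=L^{-3/2}$ otherwise, and let $B$ be the multiplier $(\beta_mw)^{1/2}(1-\chi_m)$. We define $\norm f_h=\norm{h^{1/2}f}$ and
\[
 e(f)=\norm{\nabla f}^2+\norm f_h^2+\sum_m\frac{\abs m}L\norm{f_m}^2,\qquad\norm f_\star^2=e(\chi f)+\norm{Bf}^2.
\]
Then
\begin{equation}\label{eqStarLower}
 \norm{\jr^{-1}f}^2\le\norm{w^{1/2}f}^2\le2L^{3/2}\norm f_\star^2.
\end{equation}
By \eqref{eqpprime}, every bounded Lipschitz function $\Psi$ satisfies
\begin{equation}\label{eqMultiplier}
 \norm{\Psi(p)f}_\star\le C\norm\Psi_{W^{1,\infty}}\norm f_\star.
\end{equation}
For $\gamma\in[\frac12,1]$, a symmetric function $f$ and a functional $E$, we set
\[
 \abs f_\gamma=\sum_m\norm{e^{\gamma p_m}\jr^{-1}f_m},\qquad\norm f_\gamma=\norm{e^{\gamma p}f}_\star+\abs f_\gamma,\qquad\norm E_\gamma^*=\sup_{\norm g_\star\le1}\ip E{e^{\gamma p}g}.
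\]
Here $g$ ranges over the symmetric $H^1$ functions with compact support and finitely many modes. By \eqref{eqMultiplier}, these norms are nondecreasing in $\gamma$ up to a factor $C$. By \eqref{eqStarLower} and by the Cauchy--Schwarz inequality in $m$,
\begin{equation}\label{eqEasy}
 \norm E_\gamma^*\le2L\norm{e^{\gamma p}\jr E},\qquad\abs{\mathbf 1_{B_{r_1}}f}_\gamma\le L^C\norm f_{H^1}.
\end{equation}
In particular $\abs{U^0}_\gamma\le L^C$.

Given $\nu\ge\Lambda L$, let $n=\nu/\sigma\ge L^2$ and define $R$ by $\ell(R/2)=\nu$. Thus $e^{\nu/J}\le R\le2e^{\nu/J}$, and $R$ exceeds any fixed power of $n$ when $L$ is large. We work in the space
\[
 \cH=\cH(\nu)=\bigl\{f\in H^1_0(B_R)\text{ symmetric}: f_m=0\text{ on }(3r_1,+\infty)\text{ if }\abs m>n\bigr\}.
\]
For $f\in\cH$, only the modes $1\le m\le n$ occur in $Bf$. Furthermore
\begin{equation}\label{eqWiener}
 \abs f_\gamma\le Cn\norm{e^{\gamma p}f}_\star\qquad\text{for }f\in\cH.
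\end{equation}
Indeed, we use \eqref{eqStarLower} for the modes $\abs m\le n$. The other modes live in $B_{3r_1}$, where $e$ controls $\sum m^2\norm{f_m}^2/r_1^2$.

\subsection{Estimates on the logarithmic potential}
When $z$ is complex, the forms below are extended bilinearly to complex coefficients $(f_m)$.

\begin{lemma}\label{lemPotential}
Let $\gamma\in[\frac12,1]$ and let $f,g,v$ be symmetric. Then
\begin{gather}
 \sum_{j\ne0}\sup_r\,\jr^2e^{\gamma s(r)\abs j}\abs{V_j[f,g](r)}\le C\abs f_\gamma\abs g_\gamma,\label{eqBilinear}\\
 \norm{W[f,g]v}_\gamma^*\le CL\abs f_\gamma\abs g_\gamma\abs v_\gamma.\label{eqTrilinear}
\end{gather}
If $q=\Psi(p)$ with $\Psi$ bounded and $1$-Lipschitz, and if $\abs z\le\gamma$, then
\begin{equation}\label{eqNonlocal}
 \abs{\ip{vW[v,e^{-zq}f]}{e^{zq}g}}\le C\abs v_\gamma^2\,\norm{\jr^{-1}f}\,\norm{\jr^{-1}g}.
\end{equation}
\end{lemma}

\begin{proof}
Since $\abs{s(r)-s(r')}\le\min(1,\ln(r_>/r_<))$, we have for $\abs j\ge2$
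\begin{equation}\label{eqKernel}
 e^{\abs j\abs{s(r)-s(r')}}\Bigl(\frac{r_<}{r_>}\Bigr)^{\abs j}\le C\frac{\langle r_<\rangle^2}{\langle r_>\rangle^2}.
\end{equation}
If $\abs{m-m'}=\abs j$, we deduce with \eqref{eqp} that
\[
 \jr^2e^{\gamma s(r)\abs j}\Bigl(\frac{r_<}{r_>}\Bigr)^{\abs j}\le C\langle r'\rangle^2e^{\gamma s(r')\abs j}\le C\langle r'\rangle^{-2}e^{\gamma p_m(r')+\gamma p_{m'}(r')}.
\]
Inserting this into \eqref{eqMultipole} gives \eqref{eqBilinear}. The estimate \eqref{eqTrilinear} follows by \eqref{eqp} and \eqref{eqEasy}.

In \eqref{eqNonlocal}, the multipole of order $j$ pairs $v_{m_1}(r)f_m(r)$ with $v_{m_2}(r')g_{m'}(r')$, where $\abs{m-m_1}=\abs{m'-m_2}=\abs j$. By \eqref{eqp},
\[
 \abs{p_{m'}(r')-p_m(r)}\le p_{m_1}(r)+p_{m_2}(r')-2\ell(r_<)+\abs j\abs{s(r)-s(r')}.
\]
The same bound holds for $\abs{q_{m'}(r')-q_m(r)}$. By \eqref{eqKernel}, the conjugated kernel is thus at most $Ce^{\gamma p_{m_1}(r)+\gamma p_{m_2}(r')}\jr^{-2}\langle r'\rangle^{-2}$. We conclude by the Cauchy--Schwarz inequality in $r$, $r'$ and $j$, and by summation over $m_1$ and $m_2$.
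\end{proof}

\subsection{The outer operator}
We call $v\in C^3(I;\cH)$ \emph{admissible} if
\begin{equation}\label{eqAdmissible}
 \norm{\jr^4v}_{C^3(I;H^1)}\le e^{-L}.
\end{equation}
For such a $v$, let $U=U^0+v$ and $\cL=F'(U)$. We fill the potential wells by setting $\tilde\cV(r,\theta)=\cV(\max(r,r_1),\theta)$, and we introduce the \emph{outer operator}
\[
 \cS=-\Delta+\frac iL\partial_\theta+Y,\qquad Yf=\bigl(\tilde\cV+V[v,2U^0+v]\bigr)f+2vW[v,f].
\]
Both $\cL$ and $\cS$ are regarded as symmetric forms on $\cH$. They define self-adjoint operators with compact resolvent in the $L^2$ closure of $\cH$.

By \eqref{eqAdmissible}, the potential $V[v,2U^0+v]$ is at most $L^Ce^{-L}h$ in absolute value. The nonlocal terms of $\cL$ and $\cS$ that contain $v$ have Hilbert--Schmidt norm at most $L^Ce^{-L}$. The same holds for their first three derivatives in $\tau$. Proposition~\ref{propApprox}(ii) therefore gives, for $0\le l\le3$,
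\begin{equation}\label{eqY}
\begin{gathered}
 \abs{\ip{\partial_\tau^lYf}g}\le C\norm f_h\norm g_h,\\
 \ip{Yf}f\ge\tfrac M2\norm f_h^2,\qquad\ip{\partial_\tau Yf}f\ge\tfrac12\norm f_h^2,
\end{gathered}
\end{equation}
as well as $\abs{\tilde\cV_j}\le C4^{-\abs j}w$ for $j\neq0$.

The difference between the two operators is
\[
 (\cL-\cS)f=(\cV-\tilde\cV)f+2U^0V[U,f]+2vV[U^0,f]+2vV_0[v,f].
\]
The first two terms are supported in $\overline{B_{r_1}}$, and the third depends only on $\mathbf 1_{B_{r_1}}f$. So if $\abs v_\gamma\le1$, then \eqref{eqVsup}, \eqref{eqEasy} and \eqref{eqTrilinear} give
\begin{equation}\label{eqDifference}
 \norm{(\cL-\cS)f}_\gamma^*\le R^4\norm f_{H^1}\qquad\text{for }f\in\cH.
\end{equation}

When $\cS(\tau)$ is invertible, let $\mu_1,\mu_2,\dots$ be the eigenvalues of the compact self-adjoint operator $B\cS^{-1}B$, ordered by decreasing modulus. We measure the resonances by
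\[
 P(\tau)=\prod_{\abs{\mu_j}\ge1}2\abs{\mu_j}.
\]
Let $\cX$ be the completion of $\cH$ for $\norm\cdot_\star$, and let $G=\cS^{-1}:\cX^*\to\cX$. We denote by $s_j(G)$ the infimum of the norms of the restrictions of $G$ to subspaces of codimension less than $j$.

\begin{lemma}\label{lemSingular}
If $\abs v_\gamma\le e^{-L}$ and $\cS$ is invertible, then $s_j(G)\le C_1\max(1,\abs{\mu_j})$ for every $j$, where $C_1$ does not depend on $A$ or $\Lambda$.
\end{lemma}

\begin{proof}
Where $\chi_m\ne0$, either $r\le4r_1$ or $\sigma m\le\ell+1$. In the first case $2\abs m/L\le m^2/(2r^2)+C$. In the second case $2m/L\le Mh/4$, if $K$ is large compared with $J$. Hence, by \eqref{eqY}, $\ip{\cS\chi f}{\chi f}\ge c\,e(\chi f)$ for $f\in\cH$.

We next compare $\ip{\cS\chi f}{\chi f}$ with $\ip{\cS f}{\chi^2f}$. The Laplacian contributes $\norm{\chi'f}^2$ to the difference. A potential with Fourier coefficients $\mathsf V_j$ contributes
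\[
 -\frac12\sum_{m,m'}\int_{\R^2}(\chi_m-\chi_{m'})^2\,\mathsf V_{m-m'}f_mf_{m'}.
\]
By \eqref{eqchi}, Lemma~\ref{lemPotential} and \eqref{eqStarLower}, the whole difference is at most $CL^{-2}\norm{w^{1/2}f}^2\le CL^{-1/2}\norm f_\star^2$. As $\norm{\chi^2f}_\star\le C\norm f_\star$, we obtain
\[
 \norm f_\star\le C\bigl(\norm{\cS f}_{\cX^*}+\norm{Bf}\bigr).
\]
This gives $s_j(G)\le C(1+s_j(BG))$. Since $\norm{Bg}_{\cX^*}\le\norm g$, it also gives $s_j(GB)\le C(1+\abs{\mu_j})$. Finally, $BG$ and $GB$ are adjoint to each other, so they have the same $s_j$.
\end{proof}

We now conjugate $\cS$ by the truncated weight $q=\min(\max(p,2KL),p_*)$, where $p_*>2KL$ is an arbitrary constant.

\begin{lemma}\label{lemConjugation}
If $\abs v_\gamma\le e^{-L}$ and $\abs z\le\gamma$, then $D(z)=e^{zq}\cS e^{-zq}-\cS$ satisfies
\[
 \norm{D(z)}_{\cX\to\cX^*}\le C/A,
\]
uniformly in $p_*$.
\end{lemma}

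\begin{proof}
Radial potentials and angular derivatives commute with $e^{zq}$. The radial derivative contributes
\[
 \sum_m\int_{\R^2}zq_m'(f_m'g_m-f_mg_m')-z^2(q_m')^2f_mg_m.
\]
Here $q_m'$ vanishes unless $r\ge r_1$ and $\chi_m=1$. By \eqref{eqpprime}, this contribution is at most $CL^{-1}\norm f_\star\norm g_\star$. The terms containing $v$ contribute at most $L^Ce^{-L}\norm f_\star\norm g_\star$, by \eqref{eqBilinear}, \eqref{eqNonlocal} and \eqref{eqStarLower}.

It remains to treat $\tilde\cV$. With $j=m-m'$, its matrix elements are bounded by
\[
 \abs{e^{z(q_m-q_{m'})}-1}\,\abs{\tilde\cV_j}\le C\sigma3^{-\abs j}w,
\]
and they vanish unless $\max(p_m,p_{m'})>2KL$. Let $\tilde\beta_m(r)=A\sigma$ if $m\ge L^2$ or $\chi_m(r)=1$, and $\tilde\beta_m(r)=L^{-3/2}$ otherwise. Then $\sum_m\int\tilde\beta_mw\abs{f_m}^2\le2\norm f_\star^2$. If $\tilde\beta_m=L^{-3/2}$, then $p_m=\sigma m<KL$, so a nonzero matrix element has $\abs j>L^2$ by \eqref{eqp}. The same holds with $m'$ in place of $m$. In all cases the matrix element is therefore at most $CA^{-1}2^{-\abs j}(\tilde\beta_m\tilde\beta_{m'})^{1/2}w$, and the conclusion follows by the Cauchy--Schwarz inequality.
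\end{proof}

\subsection{The weighted inverse}
The product $D(z)G$ need not be small, so a Neumann series is not available. The next lemma takes its place.

\begin{lemma}\label{lemHarnack}
Let $G$ and $D(z)$ be bounded operators on a complex Hilbert space, with $D$ holomorphic in $\{\abs z<\gamma\}$. Assume that $s_j(G)\le C_2\max(1,\abs{\mu_j})$, where $\abs{\mu_j}$ decreases to $0$, and that $D(0)=0$ and $\norm{D(z)}\le1/(4C_2)$. If $1+D(z)G$ is invertible for every $\abs z<\gamma$, then
\[
 \norm{(1+D(z)G)^{-1}}\le2P^{2\gamma/(\gamma-\abs z)},\qquad P=\prod_{\abs{\mu_j}\ge1}2\abs{\mu_j}.
\]
\end{lemma}

\begin{proof}
Cutting the spectrum of $(G^*G)^{1/2}$ at $C_2$, we write $G=G_1+G_2$ with $\norm{G_2}\le C_2$. The rank of $G_1$ is at most the number of $j$ with $\abs{\mu_j}\ge1$, and $s_j(G_1)\le C_2\abs{\mu_j}$. Then
\[
 1+DG=(1+DG_2)(1+H),\qquad H=(1+DG_2)^{-1}DG_1,
\]
where $\norm{(1+DG_2)^{-1}}\le2$ and $s_j(H)\le\abs{\mu_j}$.

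The function $\mathfrak d(z)=\det(1+H(z))$ is holomorphic, has no zeros, and equals $1$ at $z=0$. On a finite-dimensional subspace reducing $H$, the number $\abs{\mathfrak d}$ is the product of the singular values of $1+H$. The number $\abs{\mathfrak d}\,\norm{(1+H)^{-1}}$ is the same product without the smallest factor. Since $s_j(1+H)\le1+s_j(H)$, both numbers are at most $P$.

Thus $\ln(P/\abs{\mathfrak d})$ is a nonnegative harmonic function, equal to $\ln P$ at the origin. By Harnack's inequality,
\[
 \ln\norm{(1+H(z))^{-1}}\le\ln\frac P{\abs{\mathfrak d(z)}}\le\frac{\gamma+\abs z}{\gamma-\abs z}\ln P.\qedhere
\]
\end{proof}

\begin{proposition}\label{propWeighted}
Let $v$ be admissible, let $\frac12\le\gamma-\delta<\gamma\le1$, and let $\tau,\tau'\in I$ with $\abs{\tau-\tau'}\le3R^{-10}$. Assume that $\abs v_\gamma\le e^{-L}$ at $\tau$ and at $\tau'$, that $\cS(\tau')$ is invertible, and that $P(\tau')\le R^{1/2}$. If $f\in\cH$ and $\cS(\tau)f=E$ on $\cH$, then
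\[
 \norm f_{\gamma-\delta}\le Cn\,e^{2KL}P(\tau')^{3/\delta}\norm E_{\gamma-\delta}^*.
\]
\end{proposition}

\begin{proof}
Write $P=P(\tau')$, and let $\mu_j$ be the eigenvalues at $\tau'$. Lemma~\ref{lemSingular} gives $\norm{G(\tau')}\le C_1R^{1/2}$. By \eqref{eqY} and \eqref{eqStarLower}, $\norm{\cS(\tau)-\cS(\tau')}_{\cX\to\cX^*}\le R^{-7}$. Hence $\cS(\tau)$ is invertible, $\norm{G(\tau)-G(\tau')}\le1$, and
\[
 s_j(G(\tau))\le C_2\max(1,\abs{\mu_j}),\qquad C_2=C_1+1.
\]
We fix $A$ so large that Lemma~\ref{lemConjugation} gives $\norm{D(z)}\le1/(4C_2)$.

Since $e^{zq}$ is an automorphism of the complexification of $\cH$, the operator $\cS_z=e^{zq}\cS(\tau)e^{-zq}$ is invertible for every $z$. It follows that $1+D(z)G=\cS_zG$ is invertible on $\cX^*$, with inverse $1-D(z)\cS_z^{-1}$. By Lemma~\ref{lemHarnack} at $z=\gamma-\delta$, we have $\norm{\cS_z^{-1}}_{\cX^*\to\cX}\le CP^{3/\delta}$.

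Now $\cS_z(e^{zq}f)=e^{zq}E$ and $\min(p,p_*)\le q\le p+2KL$. Applying \eqref{eqMultiplier} on both sides, we obtain
\[
 \norm{e^{z\min(p,p_*)}f}_\star\le Ce^{2KL}P^{3/\delta}\norm E_z^*.
\]
We let $p_*\to\infty$, using Fatou's lemma in $m$, and conclude by \eqref{eqWiener}.
\end{proof}

\section{Exclusion of resonances}\label{secRes}

In this section $\nu\ge\Lambda L$ and an admissible $v$ are fixed.

\subsection{Small eigenvalues of the operator $\cL$}

\begin{proposition}\label{propGap}
Outside a subset of $I$ of measure at most $C/R$, we have $\norm{\cL^{-1}}_{\cH^*\to\cH}\le CR^7$, where $\cH$ carries the $H^1$ norm.
\end{proposition}

\begin{proof}
We have $\ip{\cL f}f\ge\frac12\norm{\nabla f}^2-R^2\norm f^2$. Hence only the first $CR^4$ eigenvalues $\lambda_i(\tau)$ can be less than $1$. The same inequality shows that the stated bound holds whenever no eigenvalue lies in $[-R^{-5},R^{-5}]$. It is therefore enough to prove that $\lambda_i'\ge1$ almost everywhere on $\{\abs{\lambda_i}\le R^{-5}\}$, for this set is then an interval of length at most $2R^{-5}$.

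Let $\cL f=\lambda f$ with $\norm f=1$ and $\abs\lambda\le R^{-5}$. The space $\cH$ contains all the symmetric functions of $H^1_0(B_{3r_1})$, so $\cL^0f=O(e^{-L})$ up to a factor $L^C$ in $L^2(B_{3r_1})$. In the annulus $r_1/4<r<3r_1$, the operator $\cL^0$ is local and $\cV-r^2/4L^2\ge1$. By \eqref{eqMagnetic}, Agmon's estimate with a radial weight gives
\[
 \norm f_{H^1(B_{2r_1}\setminus B_{r_1})}\le e^{-cL}.
\]
We multiply $f$ by a radial cutoff equal to $1$ on $B_{r_1}$ and supported in $B_{2r_1}$. Proposition~\ref{propApprox}(iii) then yields $\norm f_{L^2(B_{r_1})}\le CL^2e^{-cL}$.

The form $\partial_\tau\cL^0$ is the sum of a form that involves only $f|_{B_{r_1}}$, with norm at most $L^C$, and of the potential $\partial_\tau\cV\ge\frac23h$ outside $B_{r_1}$. The terms of $\partial_\tau\cL$ that contain $v$ are at most $e^{-L/2}\norm f_h^2$. Hence $\ip{\partial_\tau\cL f}f\ge1$, and the claim follows from first-order perturbation theory.
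\end{proof}

\subsection{Mean number of resonances of the operator $\cS$}
For $\abs t\le1$, let $\cS_t(\tau)=\cS(\tau)-tB^2$. The dependence on $\tau$ is not linear, so zero modes at different values of $\tau$ are not orthogonal. We first show that they satisfy a Bessel inequality, and deduce a trace bound.

\begin{lemma}\label{lemTrace}
Fix $\abs t\le1$. Let $f^i\in\ker\cS_t(\tau_i)$ be a finite family in which the functions with the same $\tau_i$ are orthonormal for the form $\partial_\tau\cS(\tau_i)$. Then
\[
 \sum_i\norm{Bf^i}^2\le CA\sqrt{L\nu}.
\]
\end{lemma}

\begin{proof}
After splitting $I$ into boundedly many intervals, we can assume that all $\tau_i$ lie in $[\tau_0,\tau_0+\varepsilon_0]$, where $\varepsilon_0$ is a small constant. Let
\[
 \cD(\tau,\tau')=\int_0^1(\partial_\tau Y)\bigl(y\tau+(1-y)\tau'\bigr)\dif y.
\]
Since $\ip{(\cS(\tau_i)-\cS(\tau_j))f^i}{f^j}=0$, we have $\ip{\cD(\tau_i,\tau_j)f^i}{f^j}=\delta_{ij}$.

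For a unit vector $(c_i)$, set $f=\sum c_if^i$ and $f^{(y)}=\sum_{\tau_i>y}c_if^i$. Let $\Xi$ be the maximum of $\norm f_h^2$ over all unit vectors, so that $\norm{f^{(y)}}_h^2\le\Xi$ as well. Expanding $\cD$ around $(\tau_0,\tau_0)$, we obtain
\begin{multline*}
 1=\ip{\partial_\tau Y(\tau_0)f}f+2\int\ip{\partial_1\cD(y,\tau_0)f^{(y)}}f\dif y\\
 +\iint\ip{\partial_1\partial_2\cD(y,y')f^{(y)}}{f^{(y')}}\dif y\dif y',
\end{multline*}
with integrals over $[\tau_0,\tau_0+\varepsilon_0]$. By \eqref{eqY}, $\frac12\Xi\le1+C\varepsilon_0\Xi$, whence $\Xi\le4$. Moreover $(-\Delta+\frac iL\partial_\theta)f=g$ on $\cH$, where
\[
 g=(tB^2-Y(\tau_0))f-\int\partial_\tau Y(y)f^{(y)}\dif y,\qquad\norm{h^{-1/2}g}\le C.
\]

We now fix $1\le m\le n$ and note that $\sum_i\abs{f^i_m(r)}^2$ is the maximum of $\abs{f_m(r)}^2$ over all unit vectors. The mode $f_me^{im\theta}$ solves $-(\Delta+m/L)(f_me^{im\theta})=g_me^{im\theta}$ in $B_R$ and vanishes on the boundary. So its gradient has norm at most $C\sqrt n$.

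Let $\tilde f=(1-\eta(r/n^3-1))f_me^{im\theta}$. We have $\ln L\le h\le C\ln n$ on its support, and therefore
\[
 \norm{\tilde f}^2\le\frac C{\ln L},\qquad\norm{(\Delta+m/L)\tilde f}^2\le C\ln n.
\]
Let $\mathsf J_m$ be the Bessel function of order $m$. The Hankel inversion formula and the Cauchy--Schwarz inequality give, for $r\le n^3$,
\[
 \abs{f_m(r)}^2\le C\,\frac{\ln n}{\ln L}\int_0^\infty\frac{\ln L\;\mathsf J_m(yr)^2}{(\ln L)^2+(y^2-m/L)^2}\,y\dif y.
\]
For $r\ge n^3$ we use $r\abs{f_m(r)}^2\le C\norm{f_m}\norm{f_m'}\le C\sqrt n$. Since $w\le L^2/r^2$ and $\int_0^\infty\mathsf J_m(y)^2\dif y/y=1/(2m)$ (see \cite[\S13.42]{Watson}), we find
\[
 \sum_i\int_0^\infty w\abs{f^i_m}^2\,r\dif r\le C\,\frac{\ln n}{\ln L}\,\frac{L^2}m.
\]
We multiply by $\beta_m$ and sum over $1\le m\le n$. As $n/L^2=\nu/(KL)$, this gives
\[
 \sum_i\norm{Bf^i}^2\le CAL\Bigl(1+\ln\frac n{L^2}\Bigr)^2\le CA\sqrt{L\nu}.\qedhere
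\]
\end{proof}

\begin{proposition}\label{propCount}
The operator $\cS(\tau)$ is invertible for all but finitely many $\tau\in I$, and
\[
 \int_I\ln P(\tau)\dif\tau\le CA\sqrt{L\nu}.
\]
\end{proposition}

\begin{proof}
By \eqref{eqY}, the eigenvalues $\lambda_i(\tau,t)$ of $\cS_t(\tau)$ increase in $\tau$ with slope at least $\frac12$. They are nonincreasing and Lipschitz in $t$, and they tend to $+\infty$ with $i$. This proves the first claim.

Let $\tau_i(t)$ be the point of $I$ where $\abs{\lambda_i(\cdot,t)}$ is minimal. The functions $\tau_i$ are Lipschitz and nondecreasing, and only finitely many of them are nonconstant. Consider a value $t$ at which they are all differentiable, and an interior point $\tau$ of $I$. By first-order perturbation theory, the numbers $\tau_i'(t)$ with $\tau_i(t)=\tau$ are the eigenvalues of $B^2$ relative to $\partial_\tau\cS(\tau)$ on $\ker\cS_t(\tau)$. If $\tau_i(t)$ is an endpoint of $I$, then $\tau_i'(t)=0$. Lemma~\ref{lemTrace} therefore gives
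\[
 \sum_i\tau_i'(t)\le CA\sqrt{L\nu}\qquad\text{for almost every }t\in(-1,1).
\]

For $0<t\le1$, let $\mathsf n(\tau,t)$ be the number of $j$ with $\abs{\mu_j(\tau)}\ge1/t$. A number $\mu\ne0$ is an eigenvalue of $B\cS^{-1}B$ exactly when $\cS_{1/\mu}$ has a nontrivial kernel, and the multiplicities agree. When $\cS(\tau)$ is invertible, each $\lambda_i(\tau,\cdot)$ vanishes at most once, since $B\cS^{-1}B$ has only countably many eigenvalues. Hence $\mathsf n(\tau,t)$ is at most the number of $i$ with $\tau_i(-t)\le\tau\le\tau_i(t)$, and
\[
 \int_I\mathsf n(\tau,t)\dif\tau\le\sum_i\bigl(\tau_i(t)-\tau_i(-t)\bigr)\le CtA\sqrt{L\nu}.
\]
The conclusion follows from $\ln P=\mathsf n(\tau,1)\ln2+\int_0^1\mathsf n(\tau,t)\dif t/t$.
\end{proof}

\section{Construction of the rotating solutions}\label{secNewton}

\subsection{The Newton scheme}

\begin{proposition}\label{propNewton}
Let $\varepsilon>0$. For every large $L$, there exist a symmetric $v\in C^3(I;H^1)$ satisfying \eqref{eqAdmissible} and a Borel set $\cG\subset I$ with $\abs{I\setminus\cG}\le\varepsilon$ such that $F(U^0+v)=0$ for every $\tau\in\cG$.
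\end{proposition}

\begin{proof}
For $k\ge0$ we set
\[
 \nu_k=\Lambda L\bigl(\tfrac32\bigr)^k,\quad\delta_k=\tfrac1J\bigl(\tfrac{19}{20}\bigr)^k,\quad\epsilon_k=e^{-\delta_k\nu_k},\quad\gamma_k=1-2\sum_{l<k}\delta_l,\quad\gamma_k'=\gamma_k-\delta_k.
\]
Thus $\epsilon_{k+1}=\epsilon_k^{1.425}$ and $\gamma_k\ge0.96$. Let $R_k$ and $\cH_k$ correspond to $\nu_k$. The spaces $\cH_k$ increase with $k$.

We construct Borel sets $I=\cG_0\supset\cG_1\supset\cdots$ and functions $v^k\in C^4(I;\cH_k)$, with $v^0=0$. We write $U^k=U^0+v^k$ and $\cO_k=\{\tau\in I:\operatorname{dist}(\tau,\cG_k)<R_k^{-10}\}$. The construction will ensure that
\begin{equation}\label{eqInd1}
 \norm{F(U^k)}_{H^{-1}}\le e^{-\nu_k/4}\quad\text{and}\quad\norm{F(U^k)}_{\gamma_k}^*\le\epsilon_k\qquad\text{on }\cO_k,
\end{equation}
and that
\begin{gather}
 \norm{v^{k+1}-v^k}_{\gamma_k'}\le\epsilon_k^{0.9}\qquad\text{on }\cO_{k+1},\label{eqInd2}\\
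 \norm{v^{k+1}-v^k}_{C^3(I;H^1)}\le e^{-\nu_{k+1}/40},\qquad\norm{v^{k+1}}_{C^4(I;H^1)}\le R_{k+1}^{C_*},\label{eqInd3}
\end{gather}
where $C_*$ is an absolute constant.

For $k=0$, \eqref{eqInd1} follows from Proposition~\ref{propApprox}(i). Assume that $v^0,\dots,v^k$ have been constructed. If $\Lambda$ is large, then $v^k$ is admissible by \eqref{eqInd3}, and $\norm{v^k}_{\gamma_k}\le e^{-L}$ on $\cO_k$ by \eqref{eqInd2}. In what follows, $n$, $R$, $\cH$, $\cL$, $\cS$ and $P$ refer to $\nu=\nu_{k+1}$ and $v=v^k$.

\smallskip
\emph{Step 1: exclusion of parameters.}
Let $\cG_{k+1}$ be the set of $\tau\in\cG_k$ at which the bound of Proposition~\ref{propGap} holds, $\cS$ is invertible, and $\ln P\le\delta_k^2\nu_k/100$. The last condition implies $P\le R^{1/2}$. Since $(19/20)^2\sqrt{3/2}>1.1$, Propositions~\ref{propGap} and~\ref{propCount} and Markov's inequality give
\begin{equation}\label{eqMeasure}
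 \abs{\cG_k\setminus\cG_{k+1}}\le CR_{k+1}^{-1}+CA\Lambda^{-1/2}(1.1)^{-k}.
\end{equation}

\smallskip
\emph{Step 2: the correction.}
Let $\cO'\subset\cO_k$ be the $3R^{-10}$-neighbourhood of $\cG_{k+1}$ in $I$. Since $\norm{\partial_\tau\cL}_{\cH\to\cH^*}\le R$, we have $\norm{\cL^{-1}}\le R^8$ on $\cO'$. For $\tau\in\cO'$, we define $\varphi\in\cH$ by $\cL\varphi=-F(U^k)$ on $\cH$. Then
\[
 \norm\varphi_{H^1}\le R^8e^{-\nu_k/4}\le e^{-\nu_k/5},\qquad R^4\norm\varphi_{H^1}\le\epsilon_k^2.
\]
We write the equation as $\cS\varphi=-F(U^k)-(\cL-\cS)\varphi$. By \eqref{eqDifference} and Proposition~\ref{propWeighted},
\begin{equation}\label{eqPhi}
 \norm\varphi_{\gamma_k'}\le Cn\,e^{2KL}\epsilon_k^{-0.03}\epsilon_k\le\epsilon_k^{0.9},
\end{equation}
if $\Lambda$ is large.

\smallskip
\emph{Step 3: dependence on $\tau$.}
Choose a smooth function $\phi:I\to[0,1]$ that equals $1$ on $\cO_{k+1}$, is supported in $\cO'$, and satisfies $\abs{\partial_\tau^l\phi}\le CR^{10l}$ for $l\le4$. We set $v^{k+1}=v^k+\phi\varphi$, so that \eqref{eqInd2} holds by \eqref{eqPhi}.

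We differentiate $\cL\varphi=-F(U^k)$ four times. The derivatives of $v^k$ of order at most three are bounded, and the fourth one enters linearly. Hence the $C^4$ norms of $\varphi$ on $\cO'$ and of $\phi\varphi$ on $I$ are at most $R^{C_0}(1+\norm{v^k}_{C^4})$, with an absolute constant $C_0$. As $R_k\le2R^{2/3}$, the second bound in \eqref{eqInd3} holds with $C_*=4C_0$.

The components of $\cO'$ have length at least $R^{-10}$. The Landau--Kolmogorov inequality on each of them gives
\[
 \norm{\phi\varphi}_{C^3(I;H^1)}\le R^{C_3}\sup_{\cO'}\norm\varphi_{H^1}^{1/4}\le R^{C_3}e^{-\nu_{k+1}/30},
\]
with an absolute constant $C_3$. This is the first bound in \eqref{eqInd3} when $J$ is large.

\smallskip
\emph{Step 4: the new error.}
Let $\tau\in\cO_{k+1}$. Then $F(U^{k+1})=F(U^k)+\cL\varphi+\cQ$, where
\[
 \cQ=2V[U^k,\varphi]\varphi+V[\varphi,\varphi](U^k+\varphi).
\]
We estimate the radial parts of these potentials by \eqref{eqVsup} and the nonradial parts by \eqref{eqTrilinear}. This gives
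\begin{equation}\label{eqQ}
 \norm\cQ_{H^{-1}}\le Re^{-2\nu_k/5},\qquad\norm\cQ_{\gamma_k'}^*\le L^C\abs\varphi_{\gamma_k'}^2+R^4\norm\varphi_{H^1}\le\epsilon_k^{1.7}.
\end{equation}

Let $\xi_m(r)=1-\eta(2r/R-1)$ for $\abs m\le n$, and $\xi_m(r)=1-\eta(r/r_1-2)$ for $\abs m>n$. The multiplier $\xi$ is bounded for the norms $\norm\cdot_{H^1}$ and $\norm\cdot_\star$, and it maps symmetric $H^1$ functions into $\cH$. Therefore
\begin{equation}\label{eqSplit}
 \ip{F(U^{k+1})}g=\ip\cQ{\xi g}+\ip{F(U^{k+1})}{(1-\xi)g}.
\end{equation}
The multiplier $1-\xi$ is supported in
\[
 \Sigma=\{\abs m\le n,\ r\ge R/2\}\cup\{\abs m>n,\ r\ge2r_1\},
\]
where $p\ge\nu_{k+1}$ by \eqref{eqp}. We claim that
\begin{equation}\label{eqLayer}
 \abs{\ip{F(U^{k+1})}{e^{\gamma_k'p}g}}\le\norm g_\star\qquad\text{if }g\text{ is supported in }\Sigma.
\end{equation}
Indeed, $U^{k+1}=v^{k+1}$ for $r\ge2r_1$, and $\norm{v^{k+1}}_{\gamma_k'}\le e^{-L}$. The term $W[U^{k+1},U^{k+1}]v^{k+1}$ contributes at most $L^Ce^{-L}\norm g_\star$, by \eqref{eqTrilinear}. The remaining terms act on each mode separately, with a radial potential bounded by $Ch$. On the part of $\Sigma$ where functions of $\cH$ may be nonzero, we have $\chi=1$. By \eqref{eqpprime}, these terms thus contribute at most
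\[
 Ce(\chi e^{\gamma_k'p}v^{k+1})^{1/2}\,e(\chi g)^{1/2}\le Ce^{-L}\norm g_\star,
\]
which proves the claim.

We apply \eqref{eqLayer} to $(1-\xi)e^{-\delta_kp}g$ and to $(1-\xi)e^{-\gamma_k'p}g$. By \eqref{eqMultiplier}, the first function has $\star$-norm at most $Ce^{-\delta_k\nu_{k+1}}\norm g_\star$. The second has $\star$-norm at most
\[
 Ce^{-\nu_{k+1}/2}\norm{e^{-p/4}g}_\star\le CLe^{-\nu_{k+1}/2}\norm g_{H^1}.
\]
Together with \eqref{eqQ} and \eqref{eqSplit}, this yields
\begin{align*}
 \norm{F(U^{k+1})}_{\gamma_{k+1}}^*&\le C\epsilon_k^{1.7}+C\epsilon_k^{1.5}\le\epsilon_{k+1},\\
 \norm{F(U^{k+1})}_{H^{-1}}&\le CRe^{-2\nu_k/5}+CLe^{-\nu_{k+1}/2}\le e^{-\nu_{k+1}/4}.
\end{align*}
This is \eqref{eqInd1} for $k+1$, and the induction is complete.

\smallskip
By \eqref{eqInd3}, the sequence $\jr^4v^k$ converges in $C^3(I;H^1)$, and the limit $v$ of $v^k$ satisfies \eqref{eqAdmissible}. By \eqref{eqInd1}, $F(U^0+v)=0$ on $\cG=\bigcap_k\cG_k$. By \eqref{eqMeasure}, $\abs{I\setminus\cG}\le CA\Lambda^{-1/2}+Ce^{-L}$, which is at most $\varepsilon$ when $\Lambda$ and $L$ are large.
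\end{proof}

\subsection{Solutions with prescribed mass}
It remains to turn the set of good masses into a set of good angular velocities.

\begin{proof}[Proof of Theorem~\ref{thmMain}]
Let $U=U^0+v$ be given by Proposition~\ref{propNewton}. For $\tau\in\cG$, it solves \eqref{eqRot} with $\Omega=1/L$, and it is smooth by elliptic regularity. By Lemma~\ref{lemCell}, $\norm{U-\cT Q_\tau}_{H^1}\le C/L$. By Proposition~\ref{propApprox}(i) and \eqref{eqAdmissible}, the function $\mathfrak m(\tau)=\norm U^2/(2\pi N)$ satisfies $\mathfrak m=\tau+O(1/L)$ in $C^1(I)$.

Let $\mu^2=M/\mathfrak m(\tau)$. The function $\tilde U=\mu^2U(\mu\,\cdot)$ solves \eqref{eqRot}, for a suitable $\omega$, with the angular velocity
\[
 \Omega=\frac{M}{L\,\mathfrak m(\tau)},
\]
and $\norm{\tilde U}^2=2\pi NM$. We have $\norm{\mu^2Q_\tau(\mu\,\cdot)-Q}_{H^1}\le C/L$. The centres of the solitons become $x_j=\zeta^j\varrho_\Omega$ with $\varrho_\Omega=\rho L/\mu$, and their phases become $\zeta^{\kappa j}e^{i\Omega x_j^\perp\cdot x/2}$. Moreover $\Omega\varrho_\Omega=\mu\rho\to\sqrt{(N-1)M}$. This proves the estimate of the theorem at $t=0$. It holds for all $t$ because the $H^1$ norm is invariant under rotations.

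The map $\tau\mapsto L\Omega$ is $C^1$-close to $\tau\mapsto M/\tau$. So the image of $\cG$ covers the interval $[1/(2L),1/L]$ up to a set of measure at most $C(\varepsilon+1/L)/L$. We take $L=2^l$ with $\varepsilon=\varepsilon_l\to0$ slowly enough, and we let $\mathcal C$ be the union of these images over all large $l$.
\end{proof}

\end{document}
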